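\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\def\qed{\hfill$\Box$\medskip}
\def\pf{\noindent\textbf{Proof}. }
\def\R{\mathbb{R}}
\def\E{\mathbf{E}}
\def\P{\mathbf{P}}
\def\K{\mathbf{K}}
\def\la{\langle}
\def\ra{\rangle}
\def\ez{\varepsilon}

\begin{document}

\centerline{\large\textbf{Superprocesses with Dependent Spatial Motion in a Turbulent Flow:}}
\centerline{\large\textbf{State Classification and Anomalous Dimension}}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We classify the states of superprocesses with general branching mechanism whose particles have no individual noise and are carried by the rough self-similar Kraichnan field on $\R^d$, of exponent $\xi\in(0,2)$. In the whole phase where trajectories split, the mass transported by the flow has an exact dimension $d_1$, given by an entropy. For every compressible field in this phase we prove that $d_2<d_1<d$, where $d_2$ is the correlation dimension. This is the multifractality predicted by perturbative renormalization, obtained here without a small parameter. With $(1+\beta)$-stable branching, the superprocess has a density with respect to the transported mass if $\beta d_1<2-\xi$ and is singular otherwise, and its dimension is $\min\{d_1,(2-\xi)/\beta\}$. For a general mechanism $\beta$ is replaced by the upper index. In particular, the classical collision criterion for absolute continuity fails in dimensions two and three.
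\end{abstract}

\section{Introduction}

Notation: We write $M(\R^d)$ for the finite measures on $\R^d$ with the weak topology, and $\la f,\mu\ra$ for $\int f\,d\mu$. The open ball with centre $y$ and radius $r$ is $B(y,r)$, and $B_r=B(0,r)$. A kernel $K$ acts on functions by $Kf$ and on measures by $\mu K$. For a matrix field $D$, put $D:\nabla^2=\sum D_{ij}\partial_i\partial_j$. A measure $m$ is \emph{exact dimensional} with dimension $\alpha$ if $\log m(B(y,r))/\log r\to\alpha$ as $r\to0$ for $m$-a.e.\ $y$. The constant $C$ may change from line to line.

\bigskip

\textit{Superprocesses with dependent spatial motion} (SDSM) go back to Wang \cite{W97,W98} and Dawson, Li and Wang \cite{DLW01}; see also \cite{SA01}. They describe large populations of critically branching particles which move by
\begin{equation}\label{1.1}
dx_i(t)=c\,dw_i(t)+V(dt,x_i(t)).
\end{equation}
Here the $w_i$ are independent Brownian motions, and $V$ is a Gaussian vector field, white in time and common to all particles. He \cite{H09} constructed the SDSM with a general branching mechanism. We consider mechanisms
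\begin{equation}\label{1.2}
\Psi(z)=\frac12\sigma z^2+\int_0^\infty(e^{-zy}-1+zy)\gamma(dy),\qquad
\sigma\ge0,\quad \int_0^\infty y\wedge y^2\,\gamma(dy)<\infty,
\end{equation}
with $\Psi\not\equiv0$. Put $\psi(z)=\Psi(z)/z$. The functions $\psi$ and $\Psi'$ are increasing and concave, they vanish at $0$, and $\psi\le\Psi'\le2\psi$. The \emph{upper index} is
$$
\beta=\limsup_{z\to\infty}\frac{\log\psi(z)}{\log z}\in[0,1].
$$

A basic problem about these processes is to classify their states. Suppose $V=0$, $c\neq0$ and $\Psi(z)=z^{1+\beta}$. Then the states are absolutely continuous if $\beta d<2$ and singular otherwise \cite{DH79,KS88,F88}; for the dimension under a general mechanism see \cite{DLG05}. For quadratic branching this says that a density exists exactly when two particles can collide. For a smooth $V$ on the line, Wang \cite{W97,W02} showed that the states are absolutely continuous if the individual noise is non-degenerate, and purely atomic if $c=0$. The latter case is constructed from excursions in \cite{DL03}, and lies outside the method of \cite{H09}, as Remark 2.2 there points out. In all these results the common noise is smooth, so it cannot separate two particles at the same point.

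We study the case where $c=0$ and $V$ is rough enough to separate them. Fix $\xi\in(0,2)$ and a \emph{compressibility} $\wp\in[0,1]$. The self-similar Kraichnan field \cite{K68,GV00} has the matrix-valued spectral measure
\begin{equation}\label{1.3}
F(dk)=F_0\Big[\wp\,\Pi_k+\frac{1-\wp}{d-1}(I-\Pi_k)\Big]\frac{dk}{|k|^{d+\xi}},
\qquad \Pi_k=\frac{kk^T}{|k|^2}.
\end{equation}
The constant $F_0>0$ only fixes the unit of time. If $d=1$, then $\wp=1$ and the second term is absent. In that case, for $\xi<1$, the increments of $V$ are those of the common noise of \cite{DLW01,H09} with the singular kernel $h(y)=|y|^{(\xi-1)/2}$. Set
\begin{equation}\label{1.4}
\zeta=2-\xi,\qquad d_2=\frac{d-\xi^2\wp}{1+\xi\wp}.
\end{equation}
The phases of such flows were found by Gaw\c{e}dzki and Vergassola \cite{GV00} and by Le Jan and Raimond \cite{LR02}. If $d_2<0$, trajectories coalesce. If $d_2>0$, they split, and the flow consists of random probability kernels $K_{s,t}$. Two particles can then collide if and only if $d_2<\zeta$. \emph{We assume $d_2>0$ throughout.}

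We define the superprocess $X_t$ in this flow as the limit of SDSMs with smooth coefficients. If $X_0=\mu$, its conditional mean given $V$ is the transported mass $\mu K_{0,t}$. For every $\mu\neq0$ and $t>0$ we prove the following.
\begin{enumerate}
\item[(i)] The measure $\mu K_{0,t}$ is exact dimensional, and its dimension $d_1$ depends only on $(d,\xi,\wp)$. If $\wp=0$, then $d_1=d$. If $\wp>0$, then
\begin{equation}\label{1.5}
d_2<d_1<d .
\end{equation}
\item[(ii)] If $\beta d_1<\zeta$, then $X_t\ll\mu K_{0,t}$. If $\beta d_1>\zeta$, then $X_t\perp\mu K_{0,t}$. For stable and quadratic branching the case of equality is singular.
\item[(iii)] The measure $X_t$ has Hausdorff dimension $\min\{d_1,\zeta/\beta\}$ on $\{X_t\neq0\}$.
\end{enumerate}
So in a compressible flow the critical index $\zeta/d_1$ is anomalous. It is strictly larger than the value $\zeta/d$ given by dimensional analysis, and strictly smaller than the value $\zeta/d_2$ given by the two-point motion. There are flows in $\R^2$ and $\R^3$ in which particles collide, while the quadratic superprocess is singular with respect to its own conditional mean. On the line we obtain singular continuous states, which do not occur in Wang's classification.

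The number $d_2$ is the exponent of the averaged two-point function of $K_{0,t}(x,\cdot)$, so (\ref{1.5}) says that the transported mass is multifractal. Anomalous exponents for this mass were predicted by expansions in small $\xi$ \cite{AA98,A00}. For smooth flows, dimensions are computed from the linearized flow \cite{LY88,BGH04}, but a rough flow has no linearization. The phase diagram of \cite{LR02} and the regularity results of \cite{DGP25} rest on the two-point motion. We know of no earlier proof of exact dimensionality, or of (\ref{1.5}), for a rough flow.

The proof has three parts. In the first part we follow a tagged particle $x$, and consider the density $R(s)$ of $K_{s,t}(x_s,\cdot)$ with respect to $\mu K_{0,t}$ at the point $x_t$. An entropy bound shows that this density exists. Along times approaching $t$ geometrically, $\log R$ is a Birkhoff sum, and its rate of growth is the dimension $d_1$. The idea of deriving a dimension from such an entropy comes from random walks on groups \cite{L83}, and the telescoping argument is used for self-similar measures in \cite{FH09}.

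In the second part we prove (\ref{1.5}). If $d_1=d$, the mass is almost uniform on small scales, as in \cite{Ho14}. This contradicts It\^o's formula, because a compressible field keeps changing the ratio of nearby masses. To prove $d_1>d_2$, we add to $V$ a slow dilation centred at the tagged particle. When it is spread over many scales, the dilation costs almost no entropy, but it divides the mass near the particle by a large constant. Spreading a symmetry over many scales is the device of the Mermin--Wagner theorem \cite{P81}, and changes of environment are used in a similar way for directed polymers \cite{La10}.

In the third part we use the spine decomposition, in the manner of \cite{EP91,LPP95}. The mass that immigrates along the spine is controlled by $\int_0^t\psi(R(s))ds$, and this gives (ii) and (iii).

Section 2 constructs the flow and the superprocess. Section 3 proves (i), and Section 4 proves (ii) and (iii).

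\begin{remark}
The results concern a fixed time and the exactly self-similar field (\ref{1.3}). We have no closed formula for $d_1$ when $\wp>0$. When $\beta d_1=\zeta$ and $\liminf_{z\to\infty}z^{-\beta}\psi(z)=0$, we find the dimension of $X_t$ but do not decide absolute continuity.
\end{remark}

\section{Construction}

\subsection{The flow of kernels}

Let $e_k(x)=e^{ik\cdot x}-1_{\{|k|\le1\}}$. Let $V=(V^M)_{M\ge1}$ be centred Gaussian fields, with independent increments in $M$, such that
$$
\E[V^M(t,x)V^M(s,y)^T]=(s\wedge t)\int_{|k|\le M}e_k(x)\overline{e_k(y)}\,F(dk).
$$
The subtraction in $e_k$ removes a divergent translation and does not affect relative motion. Let $\mathcal V^M=\sigma(V^{M'}:M'\le M)$, and define $c_M$ by $c_M^2I=F(|k|>M)$, so that $c_M^2=c_1^2M^{-\xi}$. At \emph{level $M$} the particles move by
\begin{equation}\label{2.1}
dx_i(t)=c_M\,dw_i(t)+V^M(dt,x_i(t)).
\end{equation}
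This is (\ref{1.1}) with smooth Lipschitz coefficients. Let $\K^M_{s,x}$ be the conditional law, given $V$, of the path of a particle started from $x$ at time $s$. Its marginal at time $t$ is $K^M_{s,t}(x,\cdot)$.

\begin{lemma}\label{L2.1}
There is a jointly measurable family of random path laws $\K_{s,x}$, with marginals $K_{s,t}(x,\cdot)$, that has the following properties.
\begin{enumerate}
\item[(a)] $\K^M_{s,x}=\E[\K_{s,x}|\mathcal V^M]$. The restriction of $\K_{s,x}$ to $[s,t]$ is a function of the increments of $V$ on $[s,t]$.
\item[(b)] For fixed $r<s$ and $x$, almost surely, the conditional law under $\K_{r,x}$ of the path after time $s$, given its past, is $\K_{s,x_s}$.
\item[(c)] Let $h^M,h$ be uniformly bounded measurable random functions which depend only on the increments of $V$ after time $s$. If $h^M(y)\to h(y)$ in probability for each $y$, then $K^M_{r,s}h^M(x)\to K_{r,s}h(x)$ in $L^1$.
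\end{enumerate}
\end{lemma}
\pf Let $M<M'$, and let $x$ solve (\ref{2.1}) at level $M'$ from time $s$. The continuous martingale $\int_s^t\{c_{M'}dw+(V^{M'}-V^M)(dr,x_r)\}$ has bracket $c_M^2(t-s)I$, and it is orthogonal to the fields of level at most $M$. By L\'evy's theorem it is $c_M$ times a Brownian motion independent of $\mathcal V^M$. Hence $x$ also solves (\ref{2.1}) at level $M$, and $\E[\K^{M'}_{s,x}|\mathcal V^M]=\K^M_{s,x}$.

In particular the mean of $\K^M_{s,x}$ does not depend on $M$. By Doob's inequality and martingale convergence, $\K^M_{s,x}$ is almost surely tight and converges weakly along the integers. The limit satisfies (a). The two measures compared in (b) have the same conditional expectation given $\mathcal V^M$, because (b) holds at level $M$ and the increments before and after $s$ are independent. Letting $M\to\infty$ proves (b).

Write $P_{s-r}=\E K^M_{r,s}$. By independence,
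$$
\E|K^M_{r,s}(h^M-h)(x)|\le\int P_{s-r}(x,dy)\,\E|h^M(y)-h(y)|\to0.
$$
Conditionally on $h$, we have $K^M_{r,s}h(x)\to K_{r,s}h(x)$ by (a). This gives (c). \qed

For a probability measure $\mu$, let $\P_\mu$ be the joint law of $V$ and of a path $x=(x_s)$ whose conditional law given $V$ is $\int\mu(dy)\K_{0,y}$. We call $x$ the \emph{tagged particle}, and we write $\P_y$ if $\mu=\delta_y$. Let $\mathcal F_s$ be generated by $V$ and $x$ up to time $s$.

\subsection{Relative motion}

The difference of two particles at level $M$ has generator $D^M:\nabla^2$, where
$$
D^M(z)=c_M^2I+\int_{|k|\le M}(1-\cos k\cdot z)F(dk)=M^{-\xi}D^1(Mz).
$$
We have $\|D^M(z)-D(z)\|\le c_M^2$ for all $z$, where
$$
D(z)=\int(1-\cos k\cdot z)F(dk)=|z|^\xi\,[D_L\Pi_z+D_N(I-\Pi_z)].
$$
Put $\kappa=(d-1)D_N/D_L$. By (\ref{1.3}) we have $\mathrm{div}\,D=\wp\nabla\mathrm{tr}\,D$, which reads $\xi+d-1-\kappa=\wp\xi(1+\kappa)$. Hence $\kappa+1-\xi=d_2$. We choose $F_0$ so that $D_L=2/\zeta^2$, and we set $\delta=2d_2/\zeta$.

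The next lemma identifies the two-point motion. It allows a drift, which will be needed in Subsection 3.3.

\begin{lemma}\label{L2.2}
Let $\ell$ be a continuous function of time. Let $Z^M$ start from $0$ and have generator
$$
D^M(z):\nabla^2+\big(\ell(s)z+\epsilon^M_s(z)\big)\cdot\nabla,
\qquad\text{where }\ \sup_{s,z}|\epsilon^M_s(z)|=O(M^{-2}).
$$
Then $|Z^M|^\zeta$ converges in law, on compact time intervals, to the solution of
\begin{equation}\label{2.2}
dY_s=(\delta+\zeta\ell(s)Y_s)\,ds+2\sqrt{Y_s}\,d\bar w_s,\qquad Y_0=0,
\end{equation}
where $\bar w$ is a Brownian motion.
\end{lemma}
\pf Write $D^1(z)=a_L(r)\Pi_z+a_N(r)(I-\Pi_z)$ with $r=|z|$. The coefficients are smooth and at least $c_1^2$, and they equal $c_1^2+O(r^2)$ near $0$. As $r\to\infty$, we have $a_L\sim D_Lr^\xi$ and $(d-1)a_N/a_L=\kappa+O(r^{-\xi})$. Define
$$
p(r)=\exp\int_1^r\frac{(d-1)a_N(u)}{u\,a_L(u)}du,\qquad
H'(r)=\frac{\delta}{p(r)}\int_0^r\frac{p(u)}{a_L(u)}du,\qquad H(0)=0.
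$$
Then $H(|z|)$ is $C^2$ and $D^1:\nabla^2H(|z|)=\delta$. Since $p(r)\sim Cr^\kappa$ and $d_2>0$, we get $H'(r)\sim\zeta r^{\zeta-1}$ at infinity. Also $H'(r)\le Cr$ for all $r$.

Let $H_M(r)=M^{-\zeta}H(Mr)$. Then $D^M:\nabla^2H_M(|z|)=\delta$ and $H_M'(r)\le CM^\xi r$. Locally uniformly on $[0,\infty)$,
$$
H_M(r)\to r^\zeta,\qquad rH_M'(r)\to\zeta r^\zeta,\qquad
2M^{-\xi}a_L(Mr)H_M'(r)^2\to4r^\zeta .
$$
So the drift and the bracket of $H_M(|Z^M|)$ converge locally uniformly to those of (\ref{2.2}). That equation is well posed, and the lemma follows from the diffusion approximation theorem \cite[Theorem 7.4.1]{EK86}. \qed

Fix $t>0$. For $0<\tau\le t$ define
$$
\pi_\tau=K_{t-\tau,t}(x_{t-\tau},\,x_t+\cdot\,).
$$
This is the mass released by the tagged particle at time $t-\tau$, seen from its position at time $t$. Let $\pi^M_\tau$ be the same object at level $M$.

\begin{lemma}\label{L2.3}
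\begin{enumerate}
\item[(a)] The finite-dimensional laws of $(\pi^M_\tau)$ converge to those of $(\pi_\tau)$. The latter depend neither on $t$ nor on the starting point.
\item[(b)] For $\lambda>0$, the families $(\pi_{\lambda^\zeta\tau}(\lambda\,\cdot\,))_\tau$ and $(\pi_\tau)_\tau$ have the same finite-dimensional laws.
\item[(c)] The family $(\pi_\tau)_{\tau\le t-s}$ is independent of $\mathcal F_s$.
\item[(d)] If $Y$ solves (\ref{2.2}) with $\ell=0$, then $\E\pi_\tau(B_r)=\P(Y_\tau<r^\zeta)$. In particular,
\begin{equation}\label{2.3}
\E\pi_\tau(B_r)\le C\tau^{-\delta/2}r^{d_2},\qquad
\E[1-\pi_\tau(B_r)]\le\delta\tau r^{-\zeta}.
\end{equation}
\end{enumerate}
\end{lemma}
\pf At level $M$, let particles $x^1,\dots,x^n$ branch off the tagged particle at times $r_1\le\dots\le r_n$, each with its own individual noise. Put $Z^i=x^i-x$. For bounded continuous $f_i$,
$$
\E\prod_i\la f_i,\pi^M_{t-r_i}\ra=\E\prod_i f_i(Z^i_t).
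$$
The expectation of a product function of $(x_t,x^1_t,\dots,x^n_t)$ is the mean of a nested composition of kernels. By repeated use of Lemma \ref{L2.1}(c), it converges to the same expression for $K$. So the law of $(x_t,x^1_t,\dots,x^n_t)$ converges, and hence so do the moments above. These moments determine the laws of the random probability measures.

The differences $Z^i$ form an autonomous non-degenerate diffusion. Their brackets have densities $2D^M(Z^i)$ and, for $i\ne j$, $D^M(Z^i)+D^M(Z^j)-D^M(Z^i-Z^j)$. This proves (a), and (b) follows from $D^M(\lambda z)=\lambda^\xi D^{\lambda M}(z)$. By Lemma \ref{L2.1}(b) and part (a), the conditional law of $(\pi_\tau)_{\tau\le t-s}$ given $\mathcal F_s$ is deterministic, which is (c). Finally, (d) follows from Lemma \ref{L2.2}, since $Y_\tau/2\tau$ has the gamma law with parameter $\delta/2$. \qed

\subsection{The superprocess and its spine}

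Let $\mu\in M(\R^d)$. The SDSM $X^M$ at level $M$ is, conditionally on $V$, the superprocess started from $\mu$ with motion $K^M$ and mechanism $\Psi$; see \cite{X04,LWX05} for this description of an SDSM. For a bounded measurable $f\ge0$, let $u=u^f$ be the bounded solution of
\begin{equation}\label{2.4}
u_s(x)=K_{s,t}f(x)-\int_s^tK_{s,r}\Psi(u_r)(x)\,dr,\qquad 0\le s\le t .
\end{equation}
It is obtained by Picard iteration, with $\Psi$ extended by $0$ to the negative half-line. Let $u^M$ solve the same equation with $K^M$. Then $\E[e^{-\la f,X_t^M\ra}|V]=e^{-\la u_0^M,\mu\ra}$.

\begin{theorem}\label{T2.1}
As $M\to\infty$, the measure $X^M_t$ converges in law, jointly with $V$, to a random measure $X_t$. Almost surely, for all bounded measurable $f\ge0$,
\begin{equation}\label{2.5}
\E[e^{-\la f,X_t\ra}|V]=e^{-\la u^f_0,\mu\ra}.
\end{equation}
\end{theorem}
\pf The functions $u_r$ and $u^M_r$ depend only on the increments of $V$ after time $r$. Put $e_s(x)=\limsup_M\E|u^M_s(x)-u_s(x)|$. Lemma \ref{L2.1}(c) gives
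$$
e_s\le\Psi'(\|f\|)\int_s^tP_{r-s}e_r\,dr,
$$
so $e=0$. The measures $X^M_t$ all have mean $\mu P_t$, so their laws are tight. This proves the convergence, and (\ref{2.5}) for continuous $f$. Both sides of (\ref{2.5}) are continuous under bounded pointwise convergence of $f$. The formula therefore extends from a countable family of continuous functions to all $f$. \qed

We shall use the Feynman--Kac formula in the following form. Call $(s,x)$ \emph{regular} if, for all $n$ and a.e.\ $s<r_1<\dots<r_n<t$, the law of $(x_{r_1},\dots,x_{r_n},x_t)$ under $\K_{s,x}$ is obtained by composing the kernels. By Lemma \ref{L2.1}, each fixed point is almost surely regular, and so is $(s,x_s)$ for each $s$. At a regular point, iteration shows that the solution of $v_s=K_{s,t}f-\int_s^tK_{s,r}(q_rv_r)dr$ equals $\K_{s,x}[f(x_t)\exp\{-\int_s^tq_r(x_r)dr\}]$, for all bounded measurable $f$ and $q$. In particular,
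\begin{equation}\label{2.6}
u_s(x)=\K_{s,x}\Big[f(x_t)\exp\Big\{-\int_s^t\psi(u_r(x_r))dr\Big\}\Big]\le K_{s,t}f(x).
\end{equation}
Applied to a difference of solutions, the same formula shows that $u^f_s(x)$ increases with $f$.

\begin{lemma}\label{L2.4}
Let $\mu\ne0$ and $\bar\mu=\mu/\la1,\mu\ra$. We can adjoin to $\P_{\bar\mu}$ a random measure $\hat X$ such that, for all bounded measurable $f\ge0$,
\begin{equation}\label{2.7}
\E[e^{-\la f,\hat X\ra}|V,x]=\exp\Big\{-\la u_0^f,\mu\ra-\int_0^t\Psi'(u^f_s(x_s))ds\Big\}.
\end{equation}
For every measurable $G\ge0$,
\begin{equation}\label{2.8}
\la1,\mu\ra\,\E G(V,\hat X,x_t)=\E\int G(V,X_t,y)X_t(dy).
\end{equation}
\end{lemma}
\pf Apply Theorem \ref{T2.1} from time $s$. It shows that, for a.e.\ $s$, the map $f\mapsto u_s^f(x_s)$ is the cumulant of an infinitely divisible random measure. Such cumulants are preserved by composition with the Bernstein function $\Psi'$ and by integration in $s$. So $\hat X$ exists. Now differentiate (\ref{2.4}) and (\ref{2.5}) in the direction of a bounded $h\ge0$, and use the Feynman--Kac formula. This gives
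$$
\E[\la h,X_t\ra e^{-\la f,X_t\ra}|V]
=e^{-\la u_0,\mu\ra}\int\mu(dy)\,\K_{0,y}\Big[h(x_t)e^{-\int_0^t\Psi'(u_s(x_s))ds}\Big],
$$
which is equivalent to (\ref{2.8}). \qed

\section{Dimension of the flow}

\subsection{The entropy formula}

Let $U$ be uniform on $[0,1)^d$ and independent of everything else. The cubes of generation $n\ge0$ are the sets $U+2^{-n}(j+[0,1)^d)$, $j\in\mathbb Z^d$. Let $Q_n(y)$ be the one that contains $y$. We fix $t>0$ and write
$$
Q_n=Q_n(x_t),\qquad s_j=t(1-2^{-\zeta j}),\quad j\ge0 .
$$
We first recall some facts about the differentiation of measures.

\begin{lemma}\label{L3.1}
Let $m,m'$ be probability measures, and put $\varrho_n(y)=m'(Q_n(y))/m(Q_n(y))$. Then $\varrho_n$ converges $m'$-a.e.\ to a limit $\varrho\in(0,\infty]$. The singular part of $m'$ with respect to $m$ is its restriction to $\{\varrho=\infty\}$, and $\varrho$ is the density of the rest. For $u>0$,
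$$
m'\big(\inf_n\varrho_n<e^{-u}\big)\le e^{-u},\qquad
m'\big(\sup_n\varrho_n>e^{2u}\big)\le m'(\varrho>e^u)+e^{-u}.
$$
\end{lemma}
\pf The first assertions are the martingale form of the Lebesgue decomposition. The sequence $1/\varrho_n$ under $m'$, and the sequence $\varrho_n$ under $m$, are supermartingales with mean at most $1$. Apply the maximal inequality to both, and note that $m'\le e^um$ on $\{\varrho\le e^u\}$. \qed

For a probability measure $\mu$, we define under $\P_\mu$
\begin{equation}\label{3.1}
m=\mu K_{0,t},\qquad R_n(s)=\frac{K_{s,t}(x_s,Q_n)}{m(Q_n)},\qquad R(s)=\lim_{n\to\infty}R_n(s).
\end{equation}
Given $V$, $U$ and the path up to time $s$, the point $x_t$ has law $K_{s,t}(x_s,\cdot)$. So for each $s$, Lemma \ref{L3.1} shows that $R(s)$ exists almost surely in $(0,\infty]$.

We start with $\mu=\delta_y$. Put $L_n=-\log m(Q_n)$, $g_n=\log R_n(s_1)$ and $g=\log R(s_1)$.

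\begin{lemma}\label{L3.2}
Under $\P_y$, the variable $g$ is integrable, and $d_1:=\E g/\log2$ lies in $[0,d]$. The increments of $j\mapsto\log R(s_j)$ form a stationary ergodic sequence with the law of $g$. Moreover, $L_n/n\to d_1\log2$ almost surely, and
\begin{equation}\label{3.2}
\E L_n-\E L_{n-1}\to d_1\log2,\qquad \E L_n\le\E L_0+nd_1\log2 .
\end{equation}
\end{lemma}
\pf Let $\Upsilon_j$ be the fractional part of $2^j(x_t-U)$, so that $Q_j-x_t=2^{-j}([0,1)^d-\Upsilon_j)$. The sequence $(\Upsilon_j)$ is stationary and mixing, and it is independent of $(V,x)$. The sequence $\pi_{t-s_j}(2^{-j}\,\cdot\,)$ is stationary by Lemma \ref{L2.3}(b). By Lemma \ref{L2.3}(c), its tail is independent of every $\mathcal F_{s_j}$, hence of $\mathcal F_t$, and is therefore trivial. So the pair of sequences is stationary and ergodic. Let $\vartheta$ be its shift. Then
\begin{equation}\label{3.3}
L_n=g_n+L_{n-1}\circ\vartheta=\sum_{j<n}g_{n-j}\circ\vartheta^j+L_0\circ\vartheta^n .
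\end{equation}

The number $\E L_n$ is the mean Shannon entropy of $m$ on the cubes of generation $n$. By Gibbs' inequality, the entropy on unit cubes is at most $C+(d+1)\int\log(1+|z-z'|)m(dz)$ for every $z'$. Averaging over $z'$ and using (\ref{2.3}), we get
\begin{equation}\label{3.4}
\E L_0\le C+(d+1)\,\E\int\log(1+|z|)\,\pi_t(dz)<\infty .
\end{equation}
A cube has $2^d$ children, so $\E g_n=\E L_n-\E L_{n-1}\in[0,d\log2]$.

By Lemma \ref{L3.1}, $\sup_ng_n^-$ is integrable. Fatou's lemma gives $\E g\le d\log2$, so $g$ is integrable. The second inequality of Lemma \ref{L3.1} now shows that $\sup_n|g_n|$ is integrable. Hence $\E g_n\to\E g$. Also $\E g_n\le\E g$, because relative entropy increases when a partition is refined. This proves (\ref{3.2}).

Maker's theorem \cite{M40} states that $n^{-1}\sum_{j<n}g_{n-j}\circ\vartheta^j\to\E g$ almost surely, whenever $\vartheta$ is ergodic, $g_n\to g$ almost surely and $\sup_n|g_n|$ is integrable. With (\ref{3.3}) it gives $L_n/n\to\E g$. Finally, letting $n\to\infty$ in $\log R_n(s_j)=\sum_{i<j}g_{n-i}\circ\vartheta^i$ gives $\log R(s_j)=\sum_{i<j}g\circ\vartheta^i$. \qed

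In particular $K_{s_j,t}(x_{s_j},\cdot)\ll K_{0,t}(y,\cdot)$ almost surely. For $s\le s_j$, the measure $K_{s,t}(x_s,\cdot)$ is a mixture of such measures. So for every $s<t$,
\begin{equation}\label{3.5}
K_{s,t}(x_s,\cdot)\ll K_{0,t}(y,\cdot)\qquad\P_y\text{-a.s.}
\end{equation}
The next lemma lets us pass to an arbitrary initial measure.

\begin{lemma}\label{L3.3}
Let $\mu$ be a probability measure. Almost surely, $K_{0,t}(y,\cdot)\ll\mu K_{0,t}$ for $\mu$-a.e.\ $y$.
\end{lemma}
\pf \textit{Step 1}. We show that, for each $y$, the two-point law $\E[K_{0,s}(y,\cdot)^{\otimes2}]$ is absolutely continuous on $\R^{2d}$ for a.e.\ $s$. By (\ref{2.3}) it does not charge the diagonal.

For $M\ge2$, the diffusion matrix of two particles at $(z,z')$ dominates the contribution of the modes $1<|k|\le2$. That contribution is positive definite when $z\ne z'$. Indeed, the functions $e^{ik\cdot z}$ and $e^{ik\cdot z'}$ are linearly independent along almost every radial segment, and the spherical average of $F$ is positive definite. Krylov's estimate \cite[Section 2.2]{Kr80} therefore gives
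$$
\E\int_0^{t\wedge\tau}f(s,x_1(s),x_2(s))\,ds\le C\|f\|_{L^{2d+1}}
$$
for $f\ge0$ supported in a fixed compact set off the diagonal. Here $\tau$ is the exit time from a fixed ball, and $C$ does not depend on $M$. For a large ball, $\P(\tau<t)$ is small uniformly in $M$. Letting $M\to\infty$, we see that the limiting space-time measure is absolutely continuous. This proves the claim.

\textit{Step 2}. By Fubini's theorem we can fix $s\in(0,t)$ such that Step 1 applies for $\mu$-a.e.\ $y$. Let $\Lambda=\lambda_0K_{s,t}$, where $\lambda_0$ is the standard Gaussian measure. Let $N(z)$ be a jointly measurable $\Lambda$-null set which carries the $\Lambda$-singular part of $K_{s,t}(z,\cdot)$; Lemma \ref{L3.1} provides one. For each $z$, we have $K_{s,t}(z',N(z))=0$ for Lebesgue-a.e.\ $z'$. Since $K_{0,s}$ and $K_{s,t}$ are independent, Step 1 gives, for $\mu$-a.e.\ $y$,
$$
\E_y\,K_{0,t}(y,N(x_s))=\E\iint K_{0,s}(y,dz)K_{0,s}(y,dz')K_{s,t}(z',N(z))=0 .
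$$
By (\ref{3.5}), it follows that $K_{s,t}(x_s,N(x_s))=0$. Hence $K_{s,t}(x_s,\cdot)\ll\Lambda$, and so $K_{0,t}(y,\cdot)\ll\Lambda$.

Let $k(y,\cdot)$ be the density of $K_{0,t}(y,\cdot)$ with respect to $\Lambda$, and put $\bar k=\int k(y,\cdot)\mu(dy)$. By Fubini's theorem, $k(y,\cdot)$ vanishes $\Lambda$-a.e.\ on $\{\bar k=0\}$ for $\mu$-a.e.\ $y$. This is the assertion. \qed

\begin{theorem}\label{T3.1}
The constant $d_1$ depends only on $(d,\xi,\wp)$, and $d_2\le d_1\le d$. For every probability measure $\mu$ and every $t>0$, the measure $m=\mu K_{0,t}$ is almost surely exact dimensional with dimension $d_1$. Under $\P_\mu$, we have $0<R(s)<\infty$ almost surely for each $s<t$, and almost surely
\begin{equation}\label{3.6}
\lim_{j\to\infty}\frac1j\log_2R(s_j)=\lim_{n\to\infty}\Big(-\frac1n\log_2m(Q_n)\Big)=d_1 .
\end{equation}
\end{theorem}
\pf By Lemma \ref{L3.3}, the ratio $K_{0,t}(x_0,Q_n)/m(Q_n)$ tends to $R(0)\in(0,\infty)$. So (\ref{3.6}) and the finiteness of $R(s)$ follow from Lemma \ref{L3.2} and (\ref{3.5}). Since $\Upsilon_n$ is uniform, the Borel--Cantelli lemma gives
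\begin{equation}\label{3.7}
B(x_t,n^{-2}2^{-n})\subset Q_n\subset B(x_t,\sqrt d\,2^{-n})\qquad\text{for all large }n.
\end{equation}
Given $V$, the point $x_t$ has law $m$. So $m$ is exact dimensional with dimension $d_1$.

In particular $d_1=\lim_{r\to0}\log\pi_t(B_r)/\log r$ almost surely. By Lemma \ref{L2.3}, this limit depends neither on $t$ nor on the starting point. By (\ref{2.3}) and Markov's inequality, it is at least $d_2$. \qed

If $\wp=0$, then $d_2=d$, and so $d_1=d$. In the rest of this section we take $\wp>0$.

\subsection{Comparison with the space dimension}

\begin{theorem}\label{T3.2}
If $\wp>0$, then $d_1<d$.
\end{theorem}
\pf Fix distinct non-negative functions $f_1,f_2\in C_c^\infty(B_1)$, both positive at $0$ and with integral $1$. For a measure $\pi$ with $\la f_i,\pi\ra>0$ for $i=1,2$, put
$$
\Theta(\pi)=\log\frac{\la f_1,\pi\ra}{\la f_2,\pi\ra},\qquad
h=\frac{f_1}{\la f_1,\pi\ra}-\frac{f_2}{\la f_2,\pi\ra},
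$$
$$
\Gamma(\pi)=\iint\nabla h(z)^T[D(z)+D(z')-D(z-z')]\nabla h(z')\,\pi(dz)\pi(dz').
$$
Both functionals are vaguely continuous, and they are unchanged when $\pi$ is multiplied by a constant. At Lebesgue measure, $\Theta$ vanishes and $\Gamma$ takes the value
$$
\Gamma_*=\int\Big|\int e^{ik\cdot z}(f_1-f_2)(z)dz\Big|^2k^TF(dk)k .
$$
This is positive because $\wp>0$.

\textit{Step 1}. Let $J(\theta)=(\ez^2+\theta^2)^{1/2}$ with $0<\ez\le1$. We claim that
\begin{equation}\label{3.8}
\frac1T\int_T^{2T}\E[J''(\Theta(\pi_\tau))\Gamma(\pi_\tau)]\,d\tau\le C
\end{equation}
for all $T\ge1$, where $C$ depends neither on $T$ nor on $\ez$.

Work at level $M$, and let $w$ be the individual noise of the tagged particle. The measure $\nu_\tau=K^M_{0,\tau}(0,x_\tau+\cdot\,)$ has the law of $\pi^M_\tau$. It is the conditional law, given $(V,w)$, of the position of a second particle relative to the tagged one. So by It\^o's formula,
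\begin{align*}
d\la f,\nu_\tau\ra={}&\la D^M:\nabla^2f,\nu_\tau\ra d\tau\\
&+\int\nu_\tau(dz)\nabla f(z)\cdot\big[V^M(d\tau,x_\tau+z)-V^M(d\tau,x_\tau)-c_Mdw_\tau\big].
\end{align*}
The bracket of $\Theta(\nu_\tau)$ therefore has density $\Gamma_M(\nu_\tau)$, where $\Gamma_M$ is defined like $\Gamma$ with $D^M$ in place of $D$.

Put $S=\sum_i\nu_\tau(B_1)/\la f_i,\nu_\tau\ra$. Since $|\nabla f_i|^2\le Cf_i$, we have $\la|\nabla f_i|,\nu_\tau\ra^2\le C\la f_i,\nu_\tau\ra\nu_\tau(B_1)$. Hence the drift of $\Theta(\nu_\tau)$ is at most $CS$ in absolute value. Also $|\Theta(\nu_\tau)|\le CS$.

For any probability measure $m$ and $0<r<1$, Fubini's theorem and a covering by sets of diameter less than $r$ give
$$
\int\frac{m(B(y,1))}{m(B(y,r))}m(dy)=\int m(dy')\int_{B(y',1)}\frac{m(dy)}{m(B(y,r))}\le Cr^{-d}.
$$
Thus $\E S\le C$, uniformly in $\tau$ and $M$. As $|J'|\le1$, It\^o's formula for $J(\Theta(\nu_\tau))$ on $[T,2T]$ gives (\ref{3.8}) at level $M$. To justify the logarithms, first replace $\la f_i,\nu_\tau\ra$ by $\eta+\la f_i,\nu_\tau\ra$, which preserves all the bounds, and let $\eta\to0$ by Fatou's lemma. Then Lemma \ref{L2.3}(a) and Fatou's lemma give (\ref{3.8}).

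\textit{Step 2}. Suppose that $d_1=d$. Fix $t>0$ and $k\ge1$. By (\ref{3.2}),
$$
2kd\log2-(\E L_{n+k}-\E L_{n-k})\to0\qquad\text{as }n\to\infty .
$$
Consider the proportions in which $m$ shares the mass of $Q_{n-k}$ among its subcubes of generation $n+k$. The left side above is their mean relative entropy with respect to the uniform distribution. So these proportions become equal, in probability.

Now centre at $x_t$ and magnify by $2^n$. The measure $m$ becomes a copy of $\pi_{2^{\zeta n}t}$. The subcubes get side $2^{-k}$, and $Q_{n-k}$ becomes a cube of side $2^k$ placed uniformly around the origin. Since $k$ is arbitrary, $\pi_{2^{\zeta n}t}/\la f_1,\pi_{2^{\zeta n}t}\ra$ converges vaguely, in probability, to Lebesgue measure.

Take $T=2^{\zeta n}$ in (\ref{3.8}), and substitute $\tau=Tt$ with $1\le t\le2$. Fatou's lemma gives $\Gamma_*/\ez=J''(0)\Gamma_*\le C$. This is false for small $\ez$. \qed

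\subsection{Comparison with the correlation dimension}

\begin{theorem}\label{T3.3}
If $\wp>0$, then $d_1>d_2$. For fixed $d$ and $\xi$, the difference $d_1-d_2$ is bounded away from $0$ on compact subsets of $\{\wp\in(0,1]:\wp<d/\xi^2\}$.
\end{theorem}
\pf Take $t=1$. All constants below are independent of $n$, and they are uniform for $\wp$ in a compact set as in the statement. For a large integer $n$ put
$$
r=\sqrt d\,2^{-n},\qquad W=r^{-d_2}\pi_1(B_r),\qquad T=1+r^\zeta,\qquad N=\log(T/r^\zeta).
$$
We assume that $d_1\le d_2+1/n$, and we show that this is impossible when $n$ is large.

\textit{Step 1}. By (\ref{3.2}) and (\ref{3.4}), we have $\E[-\log W]\le\E L_n+d_2\log r\le C$. By (\ref{2.3}), $\E W\le C$. So the negative part of $\log W$ has bounded mean, and there is a constant $c_0>0$ such that
\begin{equation}\label{3.9}
\P(W>2c_0)\ge1/2 .
\end{equation}

At level $M$, let $Z$ be the position of a second particle relative to the tagged one, with $Z_0=0$. Let $w$ be the individual noise of the tagged particle. Define $\rho_s$ by $\rho_s^\zeta=\sqrt N(T-s)$, and let $\mathcal T=\{|Z_s|<\rho_s\text{ for all }s\le1\}$. We split $r^{-d_2}\pi^M_1(B_r)$ into
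$$
W_{\rm in}=r^{-d_2}\P(|Z_1|<r,\ \mathcal T\,|\,V,w),\qquad
W_{\rm out}=r^{-d_2}\P(|Z_1|<r,\ \mathcal T^c\,|\,V,w).
$$

\textit{Step 2}. We estimate $W_{\rm out}$. Let $Y$ solve (\ref{2.2}) with $\ell=0$. Let $\P^*$ be the law obtained by using as density the martingale
$$
\Big(\frac{T}{T-s}\Big)^{\delta/2}\exp\Big\{-\frac{Y_s}{2(T-s)}\Big\},\qquad s\le1.
$$
On $\{Y_1\le r^\zeta\}$, its final value is at least $e^{-1/2}r^{-d_2}$. Under $\P^*$, and in the time $u=\log(T/(T-s))\in[0,N]$, the process $\tilde Y=Y_s/(T-s)$ solves
$$
d\tilde Y=(\delta-\tilde Y)du+2\tilde Y^{1/2}d\bar w,\qquad\tilde Y_0=0.
$$
Its supremum over any unit interval has a uniformly bounded fourth moment. So by Lemma \ref{L2.2},
\begin{equation}\label{3.10}
\limsup_{M\to\infty}\E W_{\rm out}\le e^{1/2}\,\P^*\Big(\sup_{u\le N}\tilde Y_u\ge\sqrt N\Big)\le C/N .
\end{equation}

\textit{Step 3}. We change the law of the field. Fix $A>0$, and take $n$ so large that $\zeta A\le N$. Choose $\Phi\in C_c^\infty(\R^d)$ with $\Phi(z)=|z|^2/2$ on $B_1$. Put
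$$
\ell(s)=\frac{A}{N(T-s)},\qquad b_s(z)=\ell(s)\rho_s\,(\nabla\Phi)(z/\rho_s).
$$
Then $b_s(z)=\ell(s)z$ for $|z|<\rho_s$. Write $b_s(z)=\int e^{ik\cdot z}\hat b_s(k)dk$, and let $b^M_s$ be the same integral restricted to $|k|\le M$.

Since $b_s$ is a gradient, $\hat b_s(k)$ is parallel to $k$. So every translate of $b^M_s$ belongs, up to an additive constant, to the Cameron--Martin space of $V^M(1,\cdot)$. Its squared norm is at most
$$
\frac1{F_0\wp}\int|\hat b_s(k)|^2|k|^{d+\xi}dk=C\ell(s)^2\rho_s^\zeta .
$$
By Girsanov's theorem there is a law $\tilde\P$ under which $V^M$ acquires the drift $b^M_s(\,\cdot-x_s)$, up to a term that is constant in space. Its relative entropy with respect to $\P$ is at most
$$
C\int_0^1\ell(s)^2\rho_s^\zeta\,ds=CA^2N^{-3/2}\int_0^1\frac{ds}{T-s}=CA^2N^{-1/2}.
$$
By Pinsker's inequality, the total variation distance between $\P$ and $\tilde\P$ is at most $CAN^{-1/4}$. The density of $\tilde\P$ is a function of $(V,w)$, so
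$$
\tilde\E W_{\rm in}=r^{-d_2}\tilde\P(|Z_1|<r,\ \mathcal T).
$$

Under $\tilde\P$, the process $Z$ has drift $b^M_s(Z_s)-b^M_s(0)$. For $|z|<\rho_s$ this drift equals $\ell(s)z+\epsilon^M_s(z)$, where $\epsilon^M_s=b^M_s-b^M_s(0)-b_s$. For fixed $n$, the error $\epsilon^M$ is uniformly smaller than any power of $1/M$. So Lemma \ref{L2.2} gives
$$
\limsup_{M\to\infty}\tilde\P(|Z_1|<r,\ \mathcal T)\le\P(Y_1\le r^\zeta),
$$
where $Y$ now solves (\ref{2.2}) with this $\ell$.

Put $\lambda_s=(T/(T-s))^{\zeta A/N}$. Then $Y_s/\lambda_s$ is the solution for $\ell=0$, run with the clock $\int_0^s\lambda_u^{-1}du$. We have $\lambda_1=e^{\zeta A}$. Since $\lambda_s^{-1}\ge1-s$, the clock at time $1$ is at least $1/2$. By Lemma \ref{L2.3}(d), we get $\P(Y_1\le r^\zeta)\le C(re^{-A})^{d_2}$. Hence
\begin{equation}\label{3.11}
\limsup_{M\to\infty}\P(W_{\rm in}>c_0)\le CAN^{-1/4}+Cc_0^{-1}e^{-Ad_2}.
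\end{equation}

\textit{Step 4}. The ball $B_r$ is open, so Lemma \ref{L2.3}(a), (\ref{3.10}) and (\ref{3.11}) give
$$
\P(W>2c_0)\le\liminf_{M\to\infty}\P(W_{\rm in}+W_{\rm out}>2c_0)
\le CAN^{-1/4}+Cc_0^{-1}\big(e^{-Ad_2}+N^{-1}\big).
$$
Choose first $A$ and then $n=n_0$ so that the right side is less than $1/2$. This contradicts (\ref{3.9}). Therefore $d_1>d_2+1/n_0$. \qed

\section{State classification}

In this section we fix $\mu\ne0$ and $t>0$, and we work under $\P_{\bar\mu}$ with the measure $\hat X$ of Lemma \ref{L2.4}. We use the notation (\ref{3.1}) with $m=\bar\mu K_{0,t}$. By (\ref{2.8}), a property holds almost surely for $(\hat X,x_t)$ if and only if, almost surely, it holds for $(X_t,y)$ at $X_t$-a.e.\ $y$. In (\ref{2.7}) we may take $f$ to depend on $(V,U,x_t)$.

For $\ez,\Lambda>0$ define
$$
G=\big\{R(s_j)\le\Lambda2^{(d_1+\ez)j}\text{ and }m(Q_j)\le\Lambda2^{-(d_1-\ez)j}\text{ for all }j\ge0\big\}.
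$$
By (\ref{3.6}), $\P(G)\to1$ as $\Lambda\to\infty$.

\begin{lemma}\label{L4.1}
For all $n$ and all $s\le s_j$, we have $\E[R_n(s)1_G]\le\Lambda2^{(d_1+\ez)j}$.
\end{lemma}
\pf Condition on $V$, $U$ and the path up to time $s_j$. Then $R(s_j)$ is the density of the law of $x_t$ with respect to $m$, evaluated at $x_t$. So the conditional mean of $R_n(s)/R(s_j)$ is at most
$$
\int\frac{K_{s,t}(x_s,Q_n(y))}{m(Q_n(y))}\,m(dy)\le1 .
$$
The lemma follows from the definition of $G$. \qed

\begin{theorem}\label{T4.1}
\begin{enumerate}
\item[(a)] If $\beta d_1<\zeta$, then $X_t\ll\mu K_{0,t}$ almost surely.
\item[(b)] If $\beta d_1>\zeta$, then $X_t\perp\mu K_{0,t}$ almost surely. The same holds if $\beta d_1=\zeta$ and $\liminf_{z\to\infty}z^{-\beta}\psi(z)>0$.
\end{enumerate}
\end{theorem}
\pf By Lemma \ref{L3.1} and (\ref{2.8}), the ratio $\hat X(Q_n)/m(Q_n)$ has an almost sure limit $\Xi\in(0,\infty]$. We must show that $\Xi<\infty$ in case (a), and that $\Xi=\infty$ in case (b).

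\textit{Step 1}. In case (a), choose $\ez$ with $\beta(d_1+\ez)<\zeta$. Take $f=\lambda1_{Q_n}/m(Q_n)$. By (\ref{2.6}), we have $u_s(x_s)\le\lambda R_n(s)$ and $\la u_0,\mu\ra\le\lambda\la1,\mu\ra$. So (\ref{2.7}), Lemma \ref{L4.1} and the concavity of $\Psi'$ give
$$
\E\big[\big(1-e^{-\lambda\hat X(Q_n)/m(Q_n)}\big)1_G\big]
\le\lambda\la1,\mu\ra+C\sum_{j\ge1}2^{-\zeta j}\,\Psi'\big(\lambda\Lambda2^{(d_1+\ez)j}\big).
$$
The series converges, and it tends to $0$ with $\lambda$. Letting $n\to\infty$ and then $\lambda\to0$ shows that $\Xi<\infty$ on $G$. Letting $\Lambda\to\infty$ proves (a).

\textit{Step 2}. In case (b) we first show that, almost surely,
\begin{equation}\label{4.1}
\sum_j2^{-\zeta j}\psi(R(s_j))=\infty .
\end{equation}
Suppose that $\beta d_1>\zeta$. Choose a small $\ez>0$ with $(\beta-\ez)(d_1-\ez)>\zeta$, and choose $z_k\to\infty$ with $\psi(z_k)\ge z_k^{\beta-\ez}$. Put $j_k=\lceil(d_1-\ez)^{-1}\log_2z_k\rceil$. By (\ref{3.6}), $R(s_{j_k})\ge z_k$ for large $k$. So the terms with index $j_k$ tend to infinity.

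Suppose that $\beta d_1=\zeta$. For large $j$, the $j$th term is at least a positive constant times $\exp\{\beta(\log R(s_j)-jd_1\log2)\}$. By Lemma \ref{L3.2}, the exponent has stationary ergodic increments with mean zero. Kesten \cite{Ke75} showed that sums of a stationary sequence which tend to infinity do so at least linearly. So the exponent does not tend to $-\infty$, and (\ref{4.1}) holds again.

\textit{Step 3}. We deduce that, almost surely,
\begin{equation}\label{4.2}
\int_0^t\psi(R(s))\,ds=\infty .
\end{equation}
Let $\mathcal G_j$ be generated by $V$, $U$, $x_t$ and the path up to time $s_j$. For $s\ge s_j$, the ratio $R(s)/R(s_j)$ is the density of $K_{s,t}(x_s,\cdot)$ with respect to $K_{s_j,t}(x_{s_j},\cdot)$ at $x_t$. Hence $\E[R(s_j)/R(s)|\mathcal G_j]\le1$.

Let $S_j$ be the average of $R(s_j)/R(s)$ over $s\in[s_j,s_{j+1}]$. Then $S_j$ is $\mathcal G_{j+1}$-measurable, and $\P(S_j\le2|\mathcal G_j)\ge1/2$. By concavity, $\psi(z/v)\ge\psi(z)/(1+v)$ for $v>0$. So Jensen's inequality gives
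$$
\int_{s_j}^{s_{j+1}}\psi(R(s))ds\ge\frac{(s_{j+1}-s_j)\psi(R(s_j))}{1+S_j}\ge\frac13a_j1_{\{S_j\le2\}},
$$
where $a_j=1\wedge[(s_{j+1}-s_j)\psi(R(s_j))]$ is $\mathcal G_j$-measurable. By (\ref{4.1}), $\sum a_j=\infty$. L\'evy's conditional Borel--Cantelli lemma now gives (\ref{4.2}).

\textit{Step 4}. Take $f=1_{Q_n}/m(Q_n)$, and put $A_n=\int_0^t\psi(u_s(x_s))ds$. Let $N_s$ be the right-continuous version of the martingale
$$
\E\big[e^{-A_n}\,\big|\,V,\,U,\,Q_n,\,(x_r)_{r\le s}\big].
$$
By (\ref{2.6}) and Lemma \ref{L2.1}(b), for a.e.\ $s$,
$$
u_s(x_s)=R_n(s)\,\E\Big[e^{-\int_s^t\psi(u_r(x_r))dr}\,\Big|\,V,\,U,\,Q_n,\,(x_r)_{r\le s}\Big]\ge R_n(s)N_s .
$$
Fix $\eta\in(0,1)$. By optional stopping, $\E[e^{-A_n};\inf_sN_s<\eta]\le\eta$. On the complementary event, $A_n\ge\eta\int_0^t\psi(R_n(s))ds$. This tends to infinity by (\ref{4.2}) and Fatou's lemma. Hence $\E e^{-A_n}\to0$. Since $\Psi'\ge\psi$, formula (\ref{2.7}) gives $\E e^{-\Xi}=0$. This proves (b). \qed

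\begin{theorem}\label{T4.2}
Almost surely, for $X_t$-a.e.\ $y$,
$$
\liminf_{r\to0}\frac{\log X_t(B(y,r))}{\log r}=\min\Big\{d_1,\frac{2-\xi}{\beta}\Big\},
$$
where the minimum is $d_1$ if $\beta=0$. If $\log\psi(z)/\log z\to\beta$ as $z\to\infty$, then $X_t$ is exact dimensional.
\end{theorem}
\pf \textit{Step 1}. We prove the lower bound. Choose $\beta'\in(\beta,1)$ if $\beta<1$, and $\beta'=1$ otherwise. Put $\alpha=\min\{d_1,\zeta/\beta'\}$. Write $\Psi'=\Psi_1'+\Psi_2'$, where
$$
\Psi_2'(z)=\int_{[1,\infty)}(1-e^{-zy})\,y\,\gamma(dy).
$$
Then $\Psi_1'(z)\le Cz^{\beta'}$ for all $z\ge0$. By (\ref{2.7}), we may write $\hat X=X^0+X^1+X^2$, where the summands are conditionally independent and correspond to $\la u_0,\mu\ra$, $\Psi_1'$ and $\Psi_2'$.

The conditional mean of $X^0(Q_n)$ is $\la1,\mu\ra m(Q_n)$. The measure $X^2$ is the sum of finitely many superprocesses started from $y_i\delta_{x_{t_i}}$ at times $t_i$. Here $(t_i,y_i)$ is a Poisson process with intensity $ds\,1_{\{y\ge1\}}y\gamma(dy)$. Given these points, the mean of $X^2(Q_n)$ is $\sum_iy_iR_n(t_i)m(Q_n)$, and $\sup_nR_n(t_i)<\infty$ by Theorem \ref{T3.1}. By Markov's inequality and the Borel--Cantelli lemma,
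$$
X^0(Q_n)+X^2(Q_n)\le n^2m(Q_n)\qquad\text{for all large }n.
$$

For $X^1$, put $\lambda_n=2^{(\alpha-3\ez)n}$. If $s\le s_j$ and $j\le n$, Lemma \ref{L4.1} gives
$$
\E[K_{s,t}(x_s,Q_n)1_G]\le\Lambda^22^{-\alpha(n-j)+2\ez n}.
$$
For $s>s_n$ we use $K_{s,t}(x_s,Q_n)\le1$. Since $\zeta\ge\beta'\alpha$, Jensen's inequality yields
\begin{align*}
\P(X^1(Q_n)>1/\lambda_n,\ G)
&\le C\int_0^t\E\big[(\lambda_nK_{s,t}(x_s,Q_n))^{\beta'}1_G\big]ds\\
&\le C\lambda_n^{\beta'}\Big(\sum_{j\le n}2^{-\zeta j-\beta'\alpha(n-j)+2\beta'\ez n}+2^{-\zeta n}\Big)
\le Cn2^{-\beta'\ez n}.
\end{align*}
This is summable. So, by (\ref{3.6}) and (\ref{3.7}), the lower limit is at least $\alpha-3\ez$ on $G$. Now let $\Lambda\to\infty$, $\ez\to0$ and $\beta'\to\beta$.

\textit{Step 2}. We prove the upper bounds. Since $\Xi>0$, (\ref{3.6}) and (\ref{3.7}) show that the upper limit of $\log\hat X(B(x_t,r))/\log r$ is at most $d_1$. This finishes the case $\beta=0$.

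Let $\beta>0$. For large $\lambda$, define $r$ by $\psi(\lambda)=r^{-\zeta-2\ez}$, and put $\tau_0=r^{\zeta+\ez}$. Take $f=\lambda1_{B(x_t,r)}$, and let $v$ solve $v'=-\Psi(v)$ with $v_0=\lambda$. By monotonicity in $f$, we have $u_{t-\tau}\le v_\tau$ at regular points. Inserting this in (\ref{2.6}) gives $u_{t-\tau}(x_{t-\tau})\ge v_\tau\pi_\tau(B_r)$. Therefore
\begin{equation}\label{4.3}
\int_0^t\Psi'(u_s(x_s))ds\ge\int_0^{\tau_0}\pi_\tau(B_r)\psi(v_\tau)d\tau .
\end{equation}
Since $(1/v)'=\psi(v)/v\ge\psi(\lambda)/\lambda$, we have
$$
I:=\int_0^{\tau_0}\psi(v_\tau)d\tau=\log\frac{\lambda}{v_{\tau_0}}\ge\log(1+\tau_0\psi(\lambda))\ge\ez\log\frac1r .
$$
By (\ref{2.3}), $\E[1-\pi_\tau(B_r)]\le\delta r^\ez$ for $\tau\le\tau_0$. So the right side of (\ref{4.3}) is at least $I/2$ with probability at least $1-2\delta r^\ez$. By (\ref{2.7}),
$$
\P\big(\hat X(B(x_t,r))<1/\lambda\big)\le e\,\E e^{-\lambda\hat X(B(x_t,r))}\le Cr^{\ez/2}.
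$$

Choose $\lambda_k\ge2^k$ with $\log\psi(\lambda_k)/\log\lambda_k\to\beta$. The Borel--Cantelli lemma shows that the lower limit is at most $(\zeta+2\ez)/\beta$. If $\log\psi(z)/\log z\to\beta$, we may take $\lambda_k=2^k$. The corresponding radii then satisfy $\log r_{k+1}/\log r_k\to1$, so the same bound holds for the upper limit. Let $\ez\to0$. \qed

We end with the consequences described in the introduction.

\begin{corollary}\label{C4.1}
\begin{enumerate}
\item[(a)] Let $\wp=0$ and $\Psi(z)=z^{1+\beta}$ with $0<\beta\le1$. Then $X_t$ almost surely has a Lebesgue density if $\beta d<2-\xi$, and it is almost surely singular otherwise.
\item[(b)] Let $\wp>0$. For every mechanism (\ref{1.2}), the measure $X_t$ almost surely has no atoms and is singular with respect to Lebesgue measure.
\item[(c)] Let $d\in\{2,3\}$, $d-2<\xi<2$ and $\wp_0=\frac12+\frac{d-2}{2\xi}$. There is $\wp_1>\wp_0$ with the following property. For $\wp_0<\wp<\wp_1$, two particles of the flow collide, but the quadratic superprocess is singular with respect to $\mu K_{0,t}$ and has exact dimension $2-\xi$.
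\end{enumerate}
\end{corollary}
\pf In (a) we have $d_1=d_2=d$. By (\ref{2.3}) and Fatou's lemma, $K_{0,t}(y,\cdot)$ has a finite lower Lebesgue density at almost all of its points. So $\mu K_{0,t}$ is absolutely continuous. It is the conditional mean of $X_t$, so $X_t$ is carried by the set where its density is positive. Now apply Theorem \ref{T4.1}.

In (b), the dimension in Theorem \ref{T4.2} lies strictly between $0$ and $d$, by Theorems \ref{T3.1} and \ref{T3.2}.

In (c), we have $\wp_0<1$. The number $d_2$ is continuous and strictly decreasing in $\wp$, and it equals $\zeta$ at $\wp_0$. For $\wp>\wp_0$, the squared Bessel process (\ref{2.2}) has dimension $\delta<2$, so it hits zero. By the uniform gap in Theorem \ref{T3.3}, we still have $d_1>\zeta$ for $\wp$ close to $\wp_0$. Apply Theorems \ref{T4.1} and \ref{T4.2} with $\beta=1$. \qed

\end{document}
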